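\documentclass[12pt]{amsart}
\usepackage{amssymb}
\title{Localization theorems for quantized symplectic singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\E}{\mathfrak{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Hyp}{\mathfrak{H}}
\newcommand{\Str}{\mathcal{O}}
\newcommand{\Cat}{\mathcal{C}}
\newcommand{\param}{\mathfrak{p}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\Supp}{\operatorname{Supp}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Coh}{\operatorname{Coh}}
\newcommand{\VA}{\operatorname{V}}
\newcommand{\md}{\operatorname{-mod}}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
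\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lem}[Thm]{Lemma}
\numberwithin{equation}{section}
\begin{document}
\begin{abstract}
Let $\A_\lambda$ be a filtered quantization of a conical symplectic singularity, and let $X$ be a $\mathbb{Q}$-factorial terminalization of that singularity. We prove that derived localization holds on $X$ whenever $\A_\lambda$ has finite homological dimension. For a symplectic resolution this makes the two conditions equivalent, which was an open question. We then construct finitely many hyperplanes in the parameter space outside of which derived localization holds and abelian localization is decided by linear inequalities. For a resolution, the integral translates of these hyperplanes also describe which quantizations of finite homological dimension are simple. The proofs combine homological duality with families of Harish-Chandra bimodules.
\end{abstract}
\maketitle

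\section{Introduction}
\subsection{Quantized symplectic singularities}
Let $Y$ be a conical symplectic singularity of dimension $2n$ over $\C$. Fix a $\mathbb{Q}$-factorial terminalization $\rho:X\rightarrow Y$. When $X$ is smooth, it is a conical symplectic resolution. The space $\param:=H^2(X^{reg},\C)$ contains a lattice $\param_\Z$ formed by the classes of line bundles on $X$. It also carries a finite arrangement of rational hyperplanes, the {\it classical walls}. We fix an ample class $\theta\in\param_\Z$ lying on no classical wall.

Every $\lambda\in\param$ gives a sheaf $\D_\lambda$ quantizing $X$ and an algebra $\A_\lambda:=\Gamma(\D_\lambda)$ quantizing $Y$. Among these algebras are the central reductions of semisimple enveloping algebras and of finite W-algebras, spherical symplectic reflection algebras, and quantized quiver varieties.

\subsection{The localization problem}
One says that {\it abelian localization} holds at $\lambda$ if $\Gamma:\Coh(\D_\lambda)\rightarrow\A_\lambda\md$ is an equivalence. {\it Derived localization} holds if $R\Gamma$ is an equivalence of the bounded derived categories. For the cotangent bundle of a flag variety, both properties were determined by Beilinson and Bernstein \cite{BB,BB2}. Their results suggest two questions about a general $X$.

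The first is whether finite homological dimension of $\A_\lambda$ implies derived localization. McGerty and Nevins \cite{MN} proved this for a class of Hamiltonian reductions, using reduction to positive characteristic. For arbitrary resolutions the question is recorded as open in \cite[Section 2.5]{Lwall}.

The second is whether localization is controlled by finitely many hyperplanes. This is expected, and the expectation is usually attributed to Bezrukavnikov and Okounkov; see \cite[Section 1.5]{BL} and \cite{Lloc}. In the cases understood so far, the hyperplanes come from an additional structure. This may be a Kirwan--Ness stratification, as in \cite{MN2}, or a category $\mathcal{O}$, as in \cite{Lloc}, where quiver varieties of finite and affine type $A$ are treated completely.

For a general resolution less is known. Braden, Proudfoot and Webster \cite{BPW}, building on Kaledin's work \cite{K2}, proved abelian localization at $\lambda+k\theta$ for $k\gg0$. By \cite{BL} and \cite[Section 2.5]{Lwall}, the locus where a given translation bimodule is not invertible is a subvariety whose asymptotic cone lies in the classical walls. These results do not say that this subvariety lies in a union of hyperplanes.

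\subsection{Main results}
We answer the first question in general.

\begin{Thm}\label{Thm:derived}
If $\A_\lambda$ has finite homological dimension, then derived localization holds at $\lambda$. When $X$ is smooth, the converse holds too.
\end{Thm}

To state our answer to the second question, consider an affine hyperplane $H\subset\param$ parallel to a classical wall. Write its equation as $d_H(\lambda):=\alpha_H(\lambda)-a_H=0$, where $\alpha_H\in\Hom(\param_\Z,\Z)$ is primitive, $\alpha_H(\theta)>0$ and $a_H\in\C$. We call $H$ {\it relevant for $\lambda$} if $d_H(\lambda)\in\Z$.

\begin{Thm}\label{Thm:hyper}
There are a finite set $\Hyp$ of affine hyperplanes parallel to classical walls and an integer $N>0$ such that the following statements hold for all $\lambda\in\param$.
\begin{enumerate}
\item Abelian localization holds at every point of $\lambda+\param_\Z$ if and only if no $H\in\Hyp$ is relevant for $\lambda$.
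\item Abelian localization holds at $\lambda$ if $d_H(\lambda)>N$ for all relevant $H\in\Hyp$. It fails if $d_H(\lambda)<-N$ for at least one relevant $H\in\Hyp$.
\item Derived localization holds at $\lambda$ if $|d_H(\lambda)|>N$ for all relevant $H\in\Hyp$.
\end{enumerate}
\end{Thm}

Thus, outside of the finitely many hyperplanes
\begin{equation}\label{eq:strips}
d_H=j,\qquad H\in\Hyp,\quad j\in\Z,\ |j|\leqslant N,
\end{equation}
derived localization always holds and (2) is a criterion for abelian localization. In particular, abelian localization holds whenever the real part of $\lambda$ is deep enough in the ample cone, with a bound independent of $\lambda$. Also, two algebras $\A_\lambda,\A_{\lambda'}$ with $\lambda-\lambda'\in\param_\Z$ are derived equivalent as soon as each of them has finite homological dimension or has its parameter outside of (\ref{eq:strips}).

The same hyperplanes govern simplicity.

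\begin{Thm}\label{Thm:simple}
Let $X$ be smooth. The algebra $\A_\lambda$ is simple and has finite homological dimension if and only if no $H\in\Hyp$ is relevant for $\lambda$.
\end{Thm}

Simplicity for very general parameters was known in many cases, see, for example, \cite{T}. The point of Theorem \ref{Thm:simple} is that the exceptional set is exactly a periodic hyperplane arrangement.

Theorem \ref{Thm:hyper} is weaker than the sharp form of the conjecture on hyperplanes. It does not decide localization at all points of (\ref{eq:strips}), and we do not prove that the numbers $a_H$ are rational. See Section \ref{S_open}.

\subsection{Method and outline}
Our method comes from Losev's proof of Rouquier's conjecture on rational Cherednik algebras \cite{Lder}, which develops a technique from \cite{BL}. That proof has two ingredients. Crossing to the opposite chamber is identified with homological duality, whose shifts record dimensions of supports. Families of Harish-Chandra bimodules then carry information between Weil generic points of a hyperplane and special points. (A point of an irreducible variety is Weil generic if it avoids a prescribed countable union of proper subvarieties.)

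In \cite{Lder} the hyperplanes are supplied in advance by the Euler element. We use the same two ingredients to produce them. Let $S$ be the locus where translation by $\theta$ is not an equivalence. Suppose that a progression $\mu+\Z\theta$ misses $S$. Then crossing to the opposite chamber is an abelian equivalence, and duality shows that all translations inside $\mu+\param_\Z$ are equivalences. So a coset that meets $S$ at all must meet it on every such progression. At a Weil generic point of a hypersurface in $S$, this forces the hypersurface to be invariant under a lattice of corank one. The conclusion resembles Sabbah's theorem on Bernstein--Sato polynomials in several variables \cite{S}.

For Theorem \ref{Thm:derived} we split the derived category into orthogonal summands and use indecomposability. This scheme goes back to \cite{BKR,BMR} and is also used in \cite{MN}. We obtain the orthogonality in characteristic zero by quantizing Grothendieck duality for $\rho$.

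Section \ref{S_prelim} collects standard facts. Section \ref{S_link} studies translation bimodules in families, and Section \ref{S_dual} contains the duality argument. The hyperplanes are constructed in Section \ref{S_hyper}. Section \ref{S_derived} treats derived localization and finishes the proofs.

\section{Preliminaries}\label{S_prelim}
\subsection{Deformations}
The group $\C^\times$ contracts $Y$ to a point, and the Poisson bracket on $\C[Y]$ has degree $-d$ for some $d>0$. The action lifts to $X$. We use the following facts, see \cite{K1,N1,N2} and the summaries in \cite{Lorbit,LMM}.

\begin{itemize}
\item[(D1)] The varieties $X,Y$ are Gorenstein and have rational singularities. The morphism $\rho$ is projective, birational and crepant. In particular, $R\Gamma(X,\Str_X)=\C[Y]$.
\item[(D2)] The variety $Y$ has finitely many symplectic leaves. So every irreducible closed Poisson subvariety of $Y$ is the closure of a leaf.
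\item[(D3)] The first Chern class identifies $\Pic(X)\otimes\C$ with $\param$.
\item[(D4)] There is a universal graded Poisson deformation $X_\param\rightarrow\param$ of $X$, and line bundles on $X$ extend to it. The morphism $X_\param\rightarrow Y_\param:=\Spec\C[X_\param]$ is projective, specializes to $\rho$ over $0$, and is an isomorphism over the complement of the classical walls.
\end{itemize}

We lift $\param_\Z$ to a subgroup of $\Pic(X)$ and write $\Str(\psi)$ for the line bundle on $X$ or $X_\param$ attached to $\psi\in\param_\Z$. Set $r:=\dim\param$. If $r=0$, then $X=Y$ and our theorems are trivial, so we assume $r>0$.

\subsection{Quantizations}
All quantizations are sheaves in the conical topology with complete and separated filtrations. The following facts can be found in \cite{BPW} and \cite[Section 2]{Lwall} for smooth $X$, and in \cite{Lorbit,Lsra,LMM} in general.

\begin{itemize}
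\item[(Q1)] There is a sheaf $\D_\param$ of flat $\C[\param]$-algebras quantizing $X_\param$ whose fiber at $\lambda$ is $\D_\lambda$. These sheaves have no higher cohomology. The algebras $\A_\param:=\Gamma(\D_\param)$ and $\A_\lambda=\A_\param\otimes_{\C[\param]}\C_\lambda$ satisfy $\gr\A_\param=\C[Y_\param]$ and $\gr\A_\lambda=\C[Y]$.
\item[(Q2)] The line bundle $\Str(\psi)$ on $X_\param$ quantizes to an invertible $\D_\param$-bimodule $\D_{\param,\psi}$. Its fiber at $\lambda$ for the right $\C[\param]$-action is a $\D_{\lambda+\psi}$-$\D_\lambda$-bimodule, to be denoted by $\D_{\lambda+\psi\leftarrow\lambda}$. We have $\D_{\param,\psi}\otimes_{\D_\param}\D_{\param,\psi'}\cong\D_{\param,\psi+\psi'}$.
\item[(Q3)] A coherent module over $\D_\lambda$ or $\D_\param$ has a good filtration. The cohomology groups of its Rees module are finitely generated over the Rees algebra of $\A_\lambda$ or $\A_\param$.
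\end{itemize}

By (Q1), the algebra $\A_\lambda$ is a Noetherian domain. By (Q3), the groups $H^i(X,\D_{\mu\leftarrow\lambda})$ are finitely generated both as left and as right modules.

For a coherent module $M$, we write $\Supp M$ for the support of $\gr M$. For a finitely generated module $K$ over $\A_\lambda$ or $\A_\param$, we write $\VA(K)$ for its associated variety.

\begin{Lem}\label{Lem:gr}
Let $M$ be a coherent module over $\D_\lambda$ or $\D_\param$ with a good filtration.
\begin{enumerate}
\item $\VA(H^i(M))\subset\Supp H^i(\gr M)$ for all $i$.
\item $\gr\Gamma(M)$ embeds into $\Gamma(\gr M)$, and the cokernel is supported inside $\Supp H^1(\gr M)$.
\end{enumerate}
\end{Lem}
\begin{proof}
Let $K^i$ be the $i$th cohomology of the Rees module of $M$, and let $\hbar$ be the Rees variable. There are exact sequences
$$0\rightarrow K^i/\hbar K^i\rightarrow H^i(\gr M)\rightarrow\ker(\hbar|_{K^{i+1}})\rightarrow0.$$
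Since $\gr H^i(M)$ is a quotient of $K^i/\hbar K^i$, we get (1). For $k\gg0$, the $\hbar$-torsion of $K^1$ embeds into $K^1/\hbar^kK^1$. The latter has a finite filtration by quotients of $K^1/\hbar K^1\subset H^1(\gr M)$. This gives (2).
\end{proof}

\subsection{The category attached to a coset}\label{SS_coset}
Fix $\lambda$ and put $\Cat:=\Coh(\D_\lambda)$. We write $D^b(\Cat)$ for the derived category of bounded complexes of $\D_\lambda$-modules with coherent cohomology.

For $\mu\in\lambda+\param_\Z$, tensoring with $\D_{\mu\leftarrow\lambda}$ identifies $\Cat$ with $\Coh(\D_\mu)$. The regular $\D_\mu$-module then corresponds to
$$L_\mu:=\D_{\lambda\leftarrow\mu}\in\Cat,\qquad \gr L_\mu=\Str(\lambda-\mu).$$
For $M\in\Cat$ and $\nu\in\lambda+\param_\Z$ we have
\begin{equation}\label{eq:Ext}
\Ext^i(L_\mu,M)=H^i(X,\D_{\mu\leftarrow\lambda}\otimes_{\D_\lambda}M),\qquad
\Ext^i(L_\mu,L_\nu)=H^i(X,\D_{\mu\leftarrow\nu}).
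\end{equation}
These groups vanish for $i>2n$. Abelian localization holds at $\mu$ exactly when $L_\mu$ is a projective generator of $\Cat$.

Everything above has a version for right modules. When abelian localization holds for right $\D_\mu$-modules, we say that {\it right localization} holds at $\mu$.

\section{Harish-Chandra bimodules and linked parameters}\label{S_link}
\subsection{Supports in the parameter space}
For a quotient algebra $K$ of $\A_\param$, set
$$\Supp_\param K:=\{\lambda\in\param\mid K\otimes_{\C[\param]}\C_\lambda\neq0\}.$$
The next lemma is due to Losev, \cite[Proposition 2.6]{Lcat}, who states it for resolutions. We include a proof to show that (D2) is all that is needed.

\begin{Lem}\label{Lem:supp}
The set $\Supp_\param K$ is Zariski closed. If a homogeneous $f\in\C[\param]$ is nilpotent in $\gr K$, then $f$ vanishes on the asymptotic cone of $\Supp_\param K$.
\end{Lem}
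\begin{proof}
The algebra $K$ has finitely many minimal primes, and their intersection is nilpotent. So we may assume that $K$ is prime. Let $K_\hbar$ be its Rees algebra and let $R$ be the image of $\C[\param][\hbar]$ in $K_\hbar$. This is a central graded domain whose nonzero elements are not zero divisors in $K_\hbar$. Clearly, $\Supp_\param K$ is contained in $Z:=\Spec R/(\hbar-1)$.

By (D2), an irreducible component of $\VA(K)\cap Y$ is the closure of a leaf. Take a general point $x$ of that leaf. By the formal product decomposition (\cite{K1}; see \cite[Section 3]{Lwall} for the quantum version), the completion of $K_\hbar$ at $x$ is a completed tensor product of the formal Weyl algebra of the leaf and an algebra $K'$. By the choice of $x$, the quotient $K'/(\hbar,\param^*)$ is finite dimensional. So $K'$ is a finitely generated $\C[[\param,\hbar]]$-module.

The Euler derivation extends to the completion of $K_\hbar$. Hence the annihilator of $K'$ in $\C[[\param,\hbar]]$ is generated by homogeneous polynomials. Completion is exact, so nonzero elements of $R$ act injectively on $K'$. It follows that $K'$ is a finitely generated faithful module over the completion of $R$ at the origin.

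For $\lambda\in Z$, let $\mathfrak{q}\subset R$ be generated by the elements $a-a(\lambda)\hbar^d$, $a\in\param^*$. By faithfulness, no power of $\hbar$ kills $K'/\mathfrak{q}K'$. Then no power of $\hbar$ kills $K_\hbar/\mathfrak{q}K_\hbar$, that is, $\lambda\in\Supp_\param K$. So $\Supp_\param K=Z$.

Finally, if $f$ is nilpotent in $\gr K$, then it is nilpotent in $K'/\hbar K'$. By faithfulness, it is nilpotent in $R/\hbar R$. The spectrum of the latter ring is the asymptotic cone of $Z$.
\end{proof}

\subsection{Linked parameters}
Let $\mu,\nu$ lie in the same coset of $\param_\Z$. We call them {\it linked}, and write $\mu\approx\nu$, if each of $L_\mu,L_\nu$ is a direct summand of a finite sum of copies of the other. This is an equivalence relation.

The functor $\mathcal{H}om(\bullet,\D_\lambda)$ shows that the analogous relation for right modules is the same. Abelian localization and right localization are therefore properties of a linkage class. Moreover, any two parameters in a coset at which abelian localization holds are linked.

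For $\psi\in\param_\Z$, set
$$S_\psi:=\{\lambda\in\param\mid\lambda\not\approx\lambda+\psi\}.$$

\begin{Prop}\label{Prop:closed}
The set $S_\psi$ is Zariski closed, and its asymptotic cone is contained in the union of the classical walls.
\end{Prop}
\begin{proof}
Consider the Harish-Chandra bimodules $\B_\psi:=\Gamma(\D_{\param,\psi})$. Let $I_\psi\subset\A_\param$ be the image of the product map $\B_{-\psi}\otimes\B_\psi\rightarrow\A_\param$.

{\it Step 1}. We claim that
\begin{equation}\label{eq:S}
S_\psi=\Supp_\param(\A_\param/I_\psi)\cup\bigl(\Supp_\param(\A_\param/I_{-\psi})-\psi\bigr).
\end{equation}
Let $\lambda$ lie outside of the right hand side. Then the identity of $L_\lambda$ is a sum of morphisms that factor through $L_{\lambda+\psi}$, and vice versa. So $\lambda\approx\lambda+\psi$.

Conversely, let $\lambda\approx\lambda+\psi$. Since $L_\lambda$ has no higher self-extensions, the complex
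$$R\Hom(L_{\lambda+\psi},L_\lambda)=R\Gamma(\D_{\param,\psi})\otimes^L_{\C[\param]}\C_\lambda$$
has cohomology only in degree $0$. For a finitely generated $\A_\param$-module $K$, the equality $K\otimes_{\C[\param]}\C_\lambda=0$ implies $K\otimes^L_{\C[\param]}\C_\lambda=0$. This follows from the Artin--Rees lemma for the Koszul complex, because $\C[\param]$ is central in a Noetherian algebra. Descending induction on $i$ now gives $H^i(\D_{\param,\psi})\otimes^L_{\C[\param]}\C_\lambda=0$ for all $i>0$.

So $\B_\psi$ surjects onto $\Hom(L_{\lambda+\psi},L_\lambda)$. In the same way, $\B_{-\psi}$ surjects onto $\Hom(L_\lambda,L_{\lambda+\psi})$. Hence $\lambda$ lies outside of the right hand side of (\ref{eq:S}).

{\it Step 2}. Let $f\in\C[\param]$ be the product of the equations of the classical walls. By (D4), the locus $f\neq0$ in $X_\param$ is affine. So some power of $f$ can be written as $\sum_ib'_ib_i$, where $b_i,b_i'$ are homogeneous sections of $\Str(\psi),\Str(-\psi)$.

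For the same reason, $H^1(X_\param,\Str(\pm\psi))$ is supported on $f=0$. By Lemma \ref{Lem:gr}(2), after multiplication by a power of $f$ the sections $b_i,b_i'$ lie in $\gr\B_{\psi},\gr\B_{-\psi}$. Thus $f$ is nilpotent in $\gr(\A_\param/I_{\pm\psi})$. It remains to apply Lemma \ref{Lem:supp} to (\ref{eq:S}).
\end{proof}

We recover the following result, proved for resolutions in \cite{BPW}.

\begin{Cor}\label{Cor:deep}
Let $\lambda\in\param$. For $k\gg0$, abelian localization holds at $\lambda+k\theta$ and right localization holds at $\lambda-k\theta$.
\end{Cor}
\begin{proof}
Since $\theta$ lies on no classical wall, the line $\lambda+\C\theta$ meets $S_\theta$ in a finite set. So there is $k_0$ such that the parameters $\lambda+k\theta$, $k\geqslant k_0$, are all linked.

Take $M\in\Cat$ with a good filtration. For $k\gg0$, the sheaf $\gr M\otimes\Str(k\theta)$ is globally generated and has no higher cohomology. By Lemma \ref{Lem:gr} and (\ref{eq:Ext}), $M$ is a quotient of a sum of copies of $L_{\lambda+k\theta}$, and $\Ext^{>0}(L_{\lambda+k\theta},M)=0$. Both properties depend only on the linkage class of $\lambda+k\theta$. So they hold for all $k\geqslant k_0$, whatever $M$ is. The proof for right modules is the same.
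\end{proof}

\section{Homological duality}\label{S_dual}
Throughout this section we assume that
\begin{itemize}
\item[($*$)] both abelian localization and right localization hold at $\mu$.
\end{itemize}
We take $\mu$ as the base point in Section \ref{SS_coset} and write $\A:=\A_\mu$, $\D:=\D_\mu$.

\subsection{Dimensions of supports}
Assumption ($*$) allows us to compare homological duality on $X$ with homological duality on $Y$. We use the comparison in the same way as \cite{BL,Lder}.

\begin{Lem}\label{Lem:finite}
Let $K\neq0$ be a finitely generated $\A$-module and $M:=\D\otimes_\A K$. Let $V$ be an irreducible component of $\VA(K)$ of maximal dimension. Then the fiber of $\Supp M\rightarrow Y$ over the generic point of $V$ is finite and nonempty.
\end{Lem}
\begin{proof}
Let $c$ be the codimension of $\Supp M$ in $X$. Since $X$ is Gorenstein, at the generic point of a component of codimension $c$ the sheaf $\mathcal{E}xt^i(\gr M,\Str_X)$ is nonzero exactly for $i=c$. The spectral sequence of a good filtration degenerates at that point. So $\mathcal{E}xt^c_\D(M,\D)\neq0$.

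By ($*$), the functors $\D\otimes_\A\bullet$ and $\bullet\otimes_\A\D$ are both exact. Using a free resolution of $K$, we get
$$\mathcal{E}xt^c_\D(M,\D)\cong\Ext^c_\A(K,\A)\otimes_\A\D.$$
Hence $\Ext^c_\A(K,\A)\neq0$. On the other hand, $Y$ is Cohen--Macaulay, so $\Ext^i_\A(K,\A)=0$ for $i<2n-\dim V$. We conclude that $\dim\Supp M\leqslant\dim V$.

Since $K=\Gamma(M)$, Lemma \ref{Lem:gr}(1) gives $V\subset\rho(\Supp M)$. The claim follows.
\end{proof}

\subsection{Linking a whole coset}
The next proposition is the main step of the paper.

\begin{Prop}\label{Prop:coset}
Under assumption {\rm($*$)}, every $\nu\in\mu+\param_\Z$ is linked to $\mu$.
\end{Prop}
\begin{proof}
Set $B:=\Gamma(L_\nu)$. By (\ref{eq:Ext}), the $\A$-module $B$ has finite projective dimension and
$$\Ext^i_\A(B,\A)=H^i(X,\D_{\nu\leftarrow\mu}).$$
The sheaf $\D_{\nu\leftarrow\mu}$ is a coherent right $\D$-module. By right localization, its higher cohomology vanishes. So $B$ is projective.

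It remains to show that $B$ is a generator. Let $I\subset\A$ be its trace ideal, and suppose that $K:=\A/I$ is nonzero. Since $B$ is projective, $\Hom_\A(B,K)=0$. In the notation of Lemma \ref{Lem:finite}, this says that $M':=\D_{\nu\leftarrow\mu}\otimes_\D M$ has no nonzero global sections.

However, $\gr M'=\gr M\otimes\Str(\nu-\mu)$ has the same support as $\gr M$. By Lemma \ref{Lem:finite}, at the generic point of $V$ the module $H^1(\gr M')$ vanishes and $\Gamma(\gr M')$ does not. Lemma \ref{Lem:gr}(2) gives $\Gamma(M')\neq0$, a contradiction.
\end{proof}

\subsection{Simplicity}
\begin{Prop}\label{Prop:simple}
If $X$ is smooth and {\rm($*$)} holds, then $\A$ is simple.
\end{Prop}
\begin{proof}
Let $I\subsetneq\A$ be a two-sided ideal. Apply Lemma \ref{Lem:finite} to $K:=\A/I$, so that $M=\D/\D I$. There is an irreducible component $Z$ of $\Supp M$ with $\rho(Z)=V$ and $\dim Z=\dim V$. By (D2), $V$ is the closure of a symplectic leaf.

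The left ideal $\D I$ is stable under commutators with elements of $\A$. So the Hamiltonian vector fields of the functions $\rho^*g$, $g\in\C[Y]$, are tangent to $Z$. At a general point $z\in Z$, the symplectic form on the span of these vector fields has rank $\dim V$, the rank of the Poisson bracket at $\rho(z)$. Hence $T_zZ$ is a symplectic subspace of $T_zX$.

By Gabber's theorem \cite{G}, it is also coisotropic. So $Z=X$ and $V=Y$. Since $\C[Y]$ is a domain, $I=0$.
\end{proof}

\section{Hyperplanes}\label{S_hyper}
\subsection{The exceptional set}
Let $\E\subset\param$ consist of all $\lambda$ such that $\lambda+\param_\Z$ is not a single linkage class. This set is stable under $\param_\Z$ and contains every $S_\psi$. By Corollary \ref{Cor:deep} and Proposition \ref{Prop:coset}, the following conditions are equivalent:
\begin{itemize}
\item[(a)] $\lambda\notin\E$;
\item[(b)] abelian localization holds at every point of $\lambda+\param_\Z$;
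\item[(c)] ($*$) holds at some point of $\lambda+\param_\Z$.
\end{itemize}

Write $S:=S_\theta$. If a progression $\mu+\Z\theta$ misses $S$, then all its members are linked. By Corollary \ref{Cor:deep}, ($*$) then holds at $\mu$. Therefore
\begin{equation}\label{eq:meets}
\lambda\in\E\quad\Longrightarrow\quad\lambda+\param_\Z\subset S+\Z\theta.
\end{equation}

\begin{Prop}\label{Prop:arrangement}
Every irreducible component of $S$ of codimension $1$ is an affine hyperplane parallel to a classical wall. The set $\E$ is the union of the $\param_\Z$-translates of these components.
\end{Prop}
\begin{proof}
Let $Z$ be a component of codimension $1$. Choose a Weil generic $\lambda\in Z$ such that, for all $\nu\in\param_\Z$, the inclusion $\lambda+\nu\in S$ implies $Z+\nu\subset S$. Since $\lambda\in\E$, (\ref{eq:meets}) gives the following: for every $\nu\in\param_\Z$ there is $k\in\Z$ such that $Z+\nu+k\theta$ is a component of $S$.

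Let $\Lambda\subset\param_\Z$ be the stabilizer of $Z$. Since $S$ has finitely many components, the elements $\nu$ for which $Z+\nu$ is a component form finitely many cosets of $\Lambda$. So $\Lambda+\Z\theta$ has finite index in $\param_\Z$, and $\Lambda$ has rank at least $r-1$.

Being Zariski closed, $Z$ is stable under $\Lambda\otimes\C$. Hence $Z$ is an affine hyperplane. By Proposition \ref{Prop:closed}, it is parallel to a classical wall.

The translates of such components lie in $\E$. Conversely, let $\lambda\in\E$ and suppose that $\lambda+\param_\Z$ meets none of these components. Let $S'$ be the union of the remaining components of $S$. By (\ref{eq:meets}), we have $\lambda+\param_\Z\subset S'+\C\theta$. The left hand side is Zariski dense in $\param$, while the right hand side has dimension less than $r$. This is a contradiction.
\end{proof}

Define $\Hyp$ by picking one hyperplane from each $\param_\Z$-orbit that occurs in Proposition \ref{Prop:arrangement}. This is a finite set. Since $\alpha_H$ is primitive, we have $H+\param_\Z=\{\lambda\mid d_H(\lambda)\in\Z\}$. So $\lambda\in\E$ exactly when some $H\in\Hyp$ is relevant for $\lambda$. This proves (1) of Theorem \ref{Thm:hyper}.

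Note that the set of relevant hyperplanes depends only on $\lambda+\param_\Z$. By the choice of $\Hyp$, no two of them are parallel.

\subsection{Linkage inside a chamber}
\begin{Lem}\label{Lem:chamber}
There is an integer $N_1>0$ with the following property. Let $\lambda-\lambda'\in\param_\Z$. Suppose that, for every relevant $H\in\Hyp$, the integers $d_H(\lambda),d_H(\lambda')$ are either both greater than $N_1$ or both less than $-N_1$. Then $\lambda\approx\lambda'$.
\end{Lem}
\begin{proof}
Fix a basis $e_1,\ldots,e_r$ of $\param_\Z$. Each $S_{e_i}$ is a closed subvariety contained in $\E$, which is a countable union of hyperplanes. An irreducible complex variety is not a countable union of proper subvarieties. So every component of $S_{e_i}$ lies in one of those hyperplanes. Hence there is $N_0$ such that each $\mu\in\bigcup_iS_{e_i}$ has a relevant $H\in\Hyp$ with $|d_H(\mu)|\leqslant N_0$. Put
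$$N_1:=N_0+1+\max_{H\in\Hyp}\sum_{i=1}^r|\alpha_H(e_i)|.$$

Join $\lambda$ to $\lambda'$ by a path with steps $\pm e_i$ such that every vertex differs from a point of the segment $[\lambda,\lambda']$ by at most $1$ in each coordinate. Such a path is obtained by rounding the coordinates of $t(\lambda'-\lambda)$ for $t\in[0,1]$.

On the segment we have $|d_H|>N_1$ for all relevant $H$. So $|d_H|>N_0$ at every vertex. Thus no vertex lies in $\bigcup_iS_{e_i}$, and consecutive vertices are linked.
\end{proof}

\subsection{Proof of Theorem \ref{Thm:hyper}(2)}
We show that any $N\geqslant N_1$ works.

Suppose that $d_H(\lambda)>N$ for all relevant $H$. By Lemma \ref{Lem:chamber}, $\lambda\approx\lambda+k\theta$ for all $k\geqslant0$. So abelian localization holds at $\lambda$ by Corollary \ref{Cor:deep}.

Now suppose that $d_H(\lambda)<-N$ for some relevant $H$ and that abelian localization holds at $\lambda$. Pick $k$ so large that abelian localization holds at $\lambda+k\theta$ and $d_H(\lambda+k\theta)>N$. Then $\lambda\notin S_{k\theta}$.

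The set $S_{k\theta}$ is closed by Proposition \ref{Prop:closed}. So a Weil generic point $\mu$ of the hyperplane $\lambda+\ker\alpha_H$ lies outside of $S_{k\theta}$ as well. Furthermore, $H$ is the only member of $\Hyp$ relevant for such $\mu$. Lemma \ref{Lem:chamber} now gives
$$\mu-j\theta\approx\mu\approx\mu+k\theta\approx\mu+(k+j)\theta\qquad\text{for all }j\geqslant0.$$
By Corollary \ref{Cor:deep}, ($*$) holds at $\mu$. So $\mu\notin\E$. This is impossible because $H$ is relevant for $\mu$. \qed

\section{Derived localization}\label{S_derived}
\subsection{Generators}
For a collection of objects in $D^b(\Cat)$, let $\langle\ldots\rangle$ denote the smallest triangulated subcategory that contains them and is closed under direct summands.

\begin{Lem}\label{Lem:tilting}
Suppose that abelian localization holds at $\mu\in\lambda+\param_\Z$ and that $L_\mu\in\langle L_\lambda\rangle$. Then derived localization holds at $\lambda$.
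\end{Lem}
\begin{proof}
Identify $\Cat$ with $\A_\mu\md$. By (\ref{eq:Ext}), the object $L_\lambda$ has finite projective dimension, has no higher self-extensions, and has endomorphism algebra $\A_\lambda^{opp}$. By assumption, it generates the category of perfect complexes. So it is a tilting complex, and $R\Hom(L_\lambda,\bullet)$ is an equivalence by Rickard's theorem \cite{R}.
\end{proof}

The next lemma quantizes Orlov's argument on generators \cite{O}; compare with \cite{K2,BPW}.

\begin{Lem}\label{Lem:Orlov}
There is $m>0$ such that $L_\nu\in\langle L_{\nu-\theta},\ldots,L_{\nu-m\theta}\rangle$ for every $\nu\in\param$.
\end{Lem}
\begin{proof}
We construct vector bundles $F_0:=\Str_X,F_1,\ldots,F_s$ on $X$, where $s:=2n+1$. Given $F_{i-1}$, choose $k_i>0$ such that $F_{i-1}^*\otimes\Str(k_i\theta)$ is globally generated and has no higher cohomology. A finite set of homogeneous generating sections gives an exact sequence of vector bundles
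$$0\rightarrow F_{i-1}\rightarrow\Str(k_i\theta)^{\oplus a_i}\rightarrow F_i\rightarrow0.$$
Put $m:=\max_i k_i$. This number does not depend on $\nu$.

Take $\nu$ as the base point and set $\F_0:=L_\nu$. Suppose that $\F_{i-1}$ is a locally free $\D_\nu$-module with $\gr\F_{i-1}=F_{i-1}$. By the cohomology vanishing, the embedding above lifts to $\F_{i-1}\rightarrow L_{\nu-k_i\theta}^{\oplus a_i}$. Its cokernel $\F_i$ is locally free, and $\gr\F_i=F_i$.

We arrive at an exact sequence
$$0\rightarrow L_\nu\rightarrow L_{\nu-k_1\theta}^{\oplus a_1}\rightarrow\ldots\rightarrow L_{\nu-k_s\theta}^{\oplus a_s}\rightarrow\F_s\rightarrow0.$$
Its class lies in $\Ext^s(\F_s,L_\nu)=H^s(X,\mathcal{H}om(\F_s,L_\nu))$, which vanishes because $s>\dim X$. So $L_\nu$ is a direct summand of the complex formed by the middle terms.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:hyper}(3)]
Set $N:=N_1+m\max_{H\in\Hyp}\alpha_H(\theta)$. (If $\Hyp$ is empty, the maxima here and in Lemma \ref{Lem:chamber} are taken to be $0$.) Suppose that $|d_H(\lambda)|>N$ for all relevant $H$.

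By Lemma \ref{Lem:chamber}, the parameters $\lambda-m\theta,\ldots,\lambda-\theta,\lambda$ are linked. Lemma \ref{Lem:Orlov} and induction on $k$ show that $L_{\lambda+k\theta}\in\langle L_\lambda\rangle$ for all $k\geqslant0$. It remains to use Corollary \ref{Cor:deep} and Lemma \ref{Lem:tilting}.
\end{proof}

\subsection{Quantum Grothendieck duality}
The following proposition requires no assumption on $\lambda$.

\begin{Prop}\label{Prop:Groth}
For every $M\in D^b(\Cat)$, the functor $R\Gamma$ induces an isomorphism
\begin{equation}\label{eq:Groth}
R\Hom_{\D_\lambda}(M,\D_\lambda)\xrightarrow{\sim}R\Hom_{\A_\lambda}(R\Gamma(M),\A_\lambda).
\end{equation}
In particular, $R\Hom(L_\lambda,M)=0$ implies $R\Hom(M,L_\lambda)=0$.
\end{Prop}
\begin{proof}
We start with the classical statement. By (D1), we have $\rho^!\Str_Y\cong\Str_X$, and the trace map $R\rho_*\Str_X\rightarrow\Str_Y$ is an isomorphism. The Grothendieck duality isomorphism is obtained by applying $R\rho_*$ and composing with the trace. So, for any coherent sheaf $F$ on $X$, the functor $R\Gamma$ induces an isomorphism
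\begin{equation}\label{eq:classical}
R\Hom_{\Str_X}(F,\Str_X)\xrightarrow{\sim}R\Hom_{\C[Y]}(R\Gamma(F),\C[Y]).
\end{equation}

Both sides of (\ref{eq:Groth}) are triangulated functors of $M$, so we may assume that $M\in\Cat$. Choose a good filtration on $M$, and let $M_\hbar,\D_\hbar,\A_\hbar$ be the Rees objects of $M,\D_\lambda,\A_\lambda$. Since $R\Gamma(\D_\hbar)=\A_\hbar$, we have a morphism
$$R\Hom_{\D_\hbar}(M_\hbar,\D_\hbar)\rightarrow R\Hom_{\A_\hbar}(R\Gamma(M_\hbar),\A_\hbar)$$
of complexes of graded right $\A_\hbar$-modules.

The cohomology modules of both complexes are finitely generated. On the left this follows from (Q3) applied to the sheaves $\mathcal{E}xt^i(M_\hbar,\D_\hbar)$, and on the right from (Q3) applied to $M_\hbar$.

The derived reduction of this morphism modulo $\hbar$ is (\ref{eq:classical}) for $F=\gr M$. So $\hbar$ acts bijectively on the cohomology of its cone. The algebra $\A_\hbar$ is non-negatively graded and $\hbar$ has positive degree. By the graded Nakayama lemma, the cone is zero. Setting $\hbar=1$, we get (\ref{eq:Groth}).
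\end{proof}

\subsection{Proof of Theorem \ref{Thm:derived}}
Using Corollary \ref{Cor:deep}, pick $\mu\in\lambda+\param_\Z$ at which abelian localization holds.

Suppose that $\A_\lambda$ has finite homological dimension. Then $R\Gamma(L_\mu)$ is a perfect complex, and so
$$G:=\D_\lambda\otimes^L_{\A_\lambda}R\Gamma(L_\mu)\in\langle L_\lambda\rangle.$$
Complete the adjunction morphism to a triangle
$$G\rightarrow L_\mu\rightarrow M\rightarrow G[1].$$
Since $R\Gamma(\D_\lambda)=\A_\lambda$, we have $R\Gamma(M)=0$. By Proposition \ref{Prop:Groth}, there are no nonzero morphisms from $M$ to objects of $\langle L_\lambda\rangle$. So the triangle splits, and $L_\mu\cong G\oplus M$.

The endomorphism algebra of $L_\mu$ is a domain, so one of the two summands is zero. Since $\rho$ is birational, Lemma \ref{Lem:gr}(2) gives $\Gamma(L_\mu)\neq0$. Hence $L_\mu\not\cong M$, and therefore $L_\mu\cong G$. Derived localization at $\lambda$ follows from Lemma \ref{Lem:tilting}.

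Conversely, let $X$ be smooth. Then coherent $\D_\lambda$-modules locally have free resolutions of bounded length, so $\A_\mu$ has finite homological dimension. If derived localization holds at $\lambda$, then the Noetherian algebras $\A_\lambda,\A_\mu$ are derived equivalent. So $\A_\lambda$ has finite homological dimension too. \qed

\subsection{Proof of Theorem \ref{Thm:simple}}
Suppose that no $H\in\Hyp$ is relevant for $\lambda$, that is, $\lambda\notin\E$. Then ($*$) holds at $\lambda$ by Corollary \ref{Cor:deep}. The algebra $\A_\lambda$ is simple by Proposition \ref{Prop:simple} and has finite homological dimension by Theorem \ref{Thm:derived}.

Conversely, suppose that $\A_\lambda$ is simple and has finite homological dimension. Let $\mu\in\lambda+\param_\Z$ be such that $L_\mu$ is a projective generator. For $i>0$, consider the $\A_\lambda$-$\A_\mu$-bimodule
$$K:=\Ext^i(L_\lambda,L_\mu)=H^i(X,\D_{\lambda\leftarrow\mu}).$$
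By Lemma \ref{Lem:gr}(1), $\VA(K)\neq Y$. Since $K$ is finitely generated on the right, $\A_\lambda/\operatorname{Ann}K$ embeds into a finite sum of copies of $K$ as a left module. So $\operatorname{Ann}K\neq0$, and simplicity gives $K=0$.

The object $L_\lambda$ has finite projective dimension, so this vanishing shows that it is projective. By Theorem \ref{Thm:derived}, it has a nonzero morphism to every nonzero object of $\Cat$. Thus abelian localization holds at $\lambda$. The same argument applies to right modules. So ($*$) holds at $\lambda$, and $\lambda\notin\E$. \qed

\section{Open problems}\label{S_open}
\subsection{Position of the hyperplanes}
Our construction of $\Hyp$ is not explicit. We expect all $a_H$ to be rational, but the argument above does not show this. For smooth $X$, one also expects the numbers $\exp(2\pi\sqrt{-1}a_H)$ to be determined by the singularities of the quantum connection; compare with \cite[Section 1.5]{BL}.

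\subsection{The sharp form of the conjecture}
Let $X$ be smooth. By Theorems \ref{Thm:derived} and \ref{Thm:hyper}, the locus where $\A_\lambda$ has infinite homological dimension is contained in the finite union (\ref{eq:strips}). The sharp form of the conjecture asserts that this locus is itself a union of hyperplanes. To prove it for an arbitrary resolution, one has to exclude components of codimension at least two. Proposition \ref{Prop:arrangement} excludes them for the periodic set $\E$, but not for the individual sets $S_\psi$.

\end{document}
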